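# Thermalization and Mixing for the Integrable, Discrete Non-Linear Schrödinger System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing Ablowitz–Ladik (AL) system on the infinite lattice relaxes to thermal equilibrium. If the initial values are independent and identically distributed, with uniform phases and any non-zero amplitude law satisfying a moment condition, then the solution at time $t$ converges in law to the Gibbs state with the same mass density. No smallness, noise or time average is involved. We also prove that the AL flow is mixing with respect to each Gibbs state. The proofs rest on a new identity for the removal of one soliton, which every limit state satisfies and which has only one solution.

**Keywords:** discrete integrable equations, lattice dynamics, inverse spectral theory, Gibbs measures, approach to equilibrium.

## 1 Introduction

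The defocusing Ablowitz–Ladik system

$$i\dot q_k=(1-|q_k|^2)(q_{k+1}+q_{k-1}),\qquad |q_k|<1,\quad k\in\mathbb Z,\tag{1}$$

is an integrable discretization of the Nonlinear Schrödinger equation [1]. Ercolani and Lozano [9] showed how a recursion operator produces its constants of motion from the mass $H_0=-\sum\log(1-|q_k|^2)$. Such a hierarchy is believed to be the only memory that an infinite integrable system keeps of extended random data. At large times the system should look locally like the (generalized) Gibbs state with the same conserved densities. This belief underlies generalized hydrodynamics; see Spohn [20] for AL.

Results of this kind are classical for free particles [12], hard rods [4] and harmonic crystals [8, 14]. For integrable lattices with smooth non-linear interactions, the rigorous results known to us have a different character. Angelopoulos, Killip and Visan [5] proved the invariance of white noise for focusing AL. Grava and Mazzuca [11] computed the density of states of generalized Gibbs states for (1). For the Toda lattice, Aggarwal [2] established the scattering relation and the effective velocities of quasi-particles in equilibrium, and Aggarwal and Nicoletti [3] derived the hydrodynamic limit. To our knowledge, neither convergence of the full local law from data far from equilibrium, nor mixing of a Gibbs state, has been proved for such a lattice.

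The goal of this paper is to prove both for (1). We take data with random phases. For these, the higher constants of motion have zero density and only $H_0$ survives, so the limit is the ordinary Gibbs state.

The paper is organized as follows. In Section 2 we state the results and describe the free gas, which serves as our guide. Section 3 contains the spectral background. Section 4 studies the solitons near a given site at a large time. In Section 5 we identify the limit states. Two probabilistic lemmas are proved in the Appendix.

## 2 The Gibbs States and the Free Gas

### 2.1 Statement of the results

The substitution $q_y=i^y\alpha_y$ preserves all the laws considered below and turns (1) into

$$\dot\alpha_y=\rho_y^2(\alpha_{y+1}-\alpha_{y-1}),\qquad \rho_y^2=1-|\alpha_y|^2 .\tag{2}$$

This equation has a global flow on $\overline{\mathbb D}^{\mathbb Z}$. By Gronwall's inequality, a change at distance greater than $c_0t/4$ from a site affects that site at time $t$ by $O(e^{-t})$, where $c_0\ge10$ is a constant. The mass density $m_y=-\log\rho_y^2$ satisfies

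$$\dot m_y=2\operatorname{Re}(\bar\alpha_y\alpha_{y+1}-\bar\alpha_{y-1}\alpha_y).\tag{3}$$

For $\beta>0$, the *Gibbs state* $\nu_\beta$ is the product over $\mathbb Z$ of the laws $\frac\beta\pi(1-|\alpha|^2)^{\beta-1}d^2\alpha$. Its mass density is $1/\beta$. It is invariant under (2): on a ring the flow preserves $\prod\rho_y^{-2}d^2\alpha_y$ and $\sum m_y$, and the bound above lets the ring tend to the line.

By *random phase data* we mean independent $\alpha_y(0)$ with a common rotation invariant law such that

$$\bar m=\mathbb E\,m_0>0,\qquad \mathbb E\,e^{cm_0}<\infty\ \text{ for some }c>0 .$$

Examples are $\nu_\beta$ itself and data of constant modulus. A function is *local* if it depends on finitely many sites. It is *gauge invariant* if it is unchanged by $\alpha\mapsto e^{i\chi}\alpha$.

**Theorem 1.** *Take random phase data and put $\beta=1/\bar m$. For every bounded, measurable, local, gauge invariant $F$ and every continuous $G$ on $\overline{\mathbb D}^{\mathbb Z}$,*

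$$\lim_{t\to\infty}\mathbb E\big[F(\alpha(0))\,G(\alpha(t))\big]=\mathbb E\big[F(\alpha(0))\big]\int G\,d\nu_\beta .$$

*In particular, the law of $\alpha(t)$ converges weakly to $\nu_\beta$.*

Thus distinct sites become independent, and $\mathbb P(|q_0(t)|^2>s)\to(1-s)^{1/\bar m}$ for $0<s<1$, whatever the initial amplitudes were.

**Theorem 2.** *For every $\beta>0$ the AL flow is mixing with respect to $\nu_\beta$.*

### 2.2 The free gas as a guide

In a free gas, changing one velocity by $s/t$ costs almost nothing at time $0$, but moves the particle by $s$ at time $t$. So in any limit state a particle can be moved freely while the others stay fixed, and this forces Poisson statistics (compare [12]).

For random data, AL is a dense gas of solitons, one for each eigenvalue of the Lax matrix. We change an eigenvalue by rotating the phases on a half-line, which preserves the initial law exactly. Two difficulties remain. The other solitons react to the change, and a Poisson property of solitons must be converted into a statement about the $\alpha_y$. Sections 4 and 5 deal with these in turn.

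## 3 Inverse Spectral Preliminaries

We first replace the lattice by a finite chain, on which the flow is linear in the spectral data. Standard facts on orthogonal polynomials are taken from [19]. Throughout, $\lambda=d\theta/2\pi$.

### 3.1 The spectral data and their evolution

Let $N=\lceil c_0t\rceil$. Keep $\alpha_0,\dots,\alpha_{N-2}$, replace $\alpha_{N-1}$ by its uniformly distributed phase, and set $\alpha_{-1}=-1$. We observe this chain near an even site $n\in[N/3,2N/3]$, called the *cut*. There it agrees with the infinite system up to $O(e^{-t})$. All estimates are uniform in $n$.

Let $\Theta_y=\begin{pmatrix}\bar\alpha_y&\rho_y\\ \rho_y&-\alpha_y\end{pmatrix}$ act on the sites $y,y+1$. The Lax matrix is the unitary CMV matrix

$$\mathcal C=\Big(\bigoplus_{y\text{ even}}\Theta_y\Big)\Big(\bigoplus_{y\text{ odd}}\Theta_y\Big).$$

At time $0$ it has simple eigenvalues $z_k=e^{i\theta_k}$, unit eigenvectors $\psi_k$ and weights $w_k=|\psi_k(0)|^2$. We call the index $k$ a *soliton*.

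Let $\Phi_y$ and $\varphi_y=\Phi_y/\rho_0\cdots\rho_{y-1}$ be the monic and the normalized orthogonal polynomials of $\sum w_k\delta_{z_k}$. They depend only on $\alpha_0,\dots,\alpha_{y-1}$. We have

$$|\psi_k(y)|^2=w_k|\varphi_y(z_k)|^2,\qquad w_k\,|\psi_k(N-1)|^2\prod_{l\ne k}|z_k-z_l|^2=\prod_{y<N-1}\rho_y^2 ,\tag{4}$$

the second identity by Lagrange interpolation. For $|z|=1$,

$$\Big|\frac{\varphi_{y+1}}{\varphi_y}\Big|=\frac{|1-\alpha_yb_y|}{\rho_y},\qquad \sum_{y<x}\Big|\frac{\varphi_y}{\varphi_x}\Big|^2=\sum_{\Phi_x(\zeta)=0}\frac{1-|\zeta|^2}{|z-\zeta|^2},\tag{5}$$

where $b_y=z\varphi_y/\varphi_y^*$ has modulus one. Read from right to left, the chain has coefficients $-\alpha_{N-1}\bar\alpha_{N-2-y}$, and so it has the same law.

The flow fixes the $z_k$ and multiplies $w_k$ by $e^{2t\cos\theta_k}$, up to normalization [10, 13]. Write $\psi_k^t$ for the eigenvectors at time $t$. For a set $A$ of solitons put

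$$W(A)=\prod_{k\in A}w_ke^{2t\cos\theta_k}\prod_{\{k,l\}\subset A}|z_k-z_l|^2 .$$

Let $Q_y$ be the probability measure proportional to $W$ on the sets of size $y$. It is determinantal, with a projection kernel. By Heine's formula,

$$\alpha_{y-1}(t)=(-1)^{y-1}E_{Q_y}\prod_{k\in A}\bar z_k,\qquad p_k(y):=Q_y(k\in A)=\sum_{y'<y}|\psi^t_k(y')|^2 .\tag{6}$$

We measure the position of soliton $k$ relative to the cut by

$$u_k=\log\frac{p_k(n)}{1-p_k(n)} .$$

Deleting the atom at $z_j$ from the spectral measure at time $t$ gives new coefficients $\alpha^{[j]}$. They are given by (6) with $Q_y(\,\cdot\mid j\notin A)$ in place of $Q_y$.

**Lemma 1.** *Multiply the weights of any finitely supported measure on the circle by $e^{g_k}$, with $g_k$ real. Then each $u_k$ changes by at most $2\|g\|_\infty$, and each $\alpha_y$ by at most $\|g\|_\infty$.*

*Proof.* We have $\partial u_k/\partial g_l=\operatorname{Cov}(1_{k\in A},1_{l\in A})/p_k(1-p_k)$. These covariances are non-positive for $l\neq k$, and their sum over all $l$ is zero. This gives the first claim.

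Along $e^{sg}$ we have $\dot\Phi_y=-\sum_{y'<y}\langle\varphi_{y'},g\Phi_y\rangle\varphi_{y'}$. The reproducing kernel at $0$ has norm $1/\|\Phi_{y-1}\|$. Hence $|\dot\Phi_y(0)|\le\rho_{y-1}\|g\|_\infty$. □

### 3.2 Kinks

The *kink at $x$ by the angle $\chi$* multiplies $\alpha_y$ by $e^{i\chi}$ for all $y\ge x$. It preserves the law of the data. We have

$$\Theta(e^{i\chi}\alpha)=\operatorname{Diag}(e^{-i\chi},1)\,\Theta(\alpha)\operatorname{Diag}(1,e^{i\chi}),$$

and the same holds with the two diagonal factors exchanged. It follows that the new Lax matrix is conjugate, by a diagonal unitary matrix, to

$$\mathcal C_\chi=\big(1+(e^{-i\chi}-1)\delta_x\delta_x^*\big)\,\mathcal C .\tag{7}$$

For $r\geq1$, $\langle\delta_x,\mathcal C_\chi^r\delta_x\rangle$ is a polynomial in $e^{-i\chi}$ without constant term. Therefore the spectral measure $\sigma_x^\chi$ of $\delta_x$ obeys the spectral averaging formula

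$$\int_0^{2\pi}\sigma_x^\chi\,\frac{d\chi}{2\pi}=\lambda .\tag{8}$$

### 3.3 Good data

Let $\ell=\lceil\log^2t\rceil$. We write $X\prec Y$ if $|X|\le(\log t)^CY$ for a constant $C$. A quantity is *negligible* if it is $O(t^{-K})$ for every $K$. The *center* $x_k$ of a soliton is the first site where $|\psi_k|$ is maximal. Put

$$v(\theta)=-\frac{2\cos\theta}{1+\bar m},\qquad d_k=x_k+v(\theta_k)t-n,\qquad A^*=\{k:d_k<0\}.$$

**Lemma 2.** *Outside an event of probability $O(t^{-10})$ the data are **good**, meaning that the following hold.*

*(G1) $|\psi_k(y)|\le e^{-c\ell}$ whenever $|y-x_k|\ge\ell$.*

*(G2) Each $z_k$ is at distance at least $t^{-20}$ from the other eigenvalues and from the zeros of $\Phi_{x_k}$. The same holds for the reversed chain.*

*(G3) $\sum_{x\le y<x'}(m_y-\bar m)\prec|x'-x|^{1/2}$ for all $x<x'<N$.*

*(G4) Let $D$ be a region of the $(\theta,x)$ cylinder defined by at most six conditions of the forms $\theta\in$ an arc, $x\lessgtr a$, $x+v(\theta)t\lessgtr a$. Let $\phi(\theta)$ be $1$, or a function $2\log\max(|e^{i\theta}-e^{i\theta_0}|,t^{-20})$, or a difference of two such functions, or $\cot\frac{\theta_0-\theta}2$ restricted to $|\theta-\theta_0|\ge t^{-0.1}$. Then, for all such $D$ and $\phi$,*

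$$\sum_k(1_D\phi)(\theta_k,x_k)-\sum_x\int1_D\phi\,d\lambda\ \prec\ \|\phi\|_\infty+\Big(\sum_x\int1_D\phi^2d\lambda\Big)^{1/2}.$$

The proof is in the Appendix. By (G1) and the orthonormality of the $\psi_k$, an interval $J$ contains $|J|+O(\ell)$ centers. Relative to a site $x$ we split the solitons into

$$L=\{k:x_k\le x-\ell\},\qquad \mathcal N=\{k:|x_k-x|<\ell\},\qquad R=\{k:x_k\ge x+\ell\}.$$

We call the members of $L\cup R$ *far*. The logarithmic gain in $W$ from adding $k$ to a set $A$ is

$$e_A(k)=\log w_k+2t\cos\theta_k+\sum_{l\in A\setminus k}\log|z_k-z_l|^2 .$$

**Lemma 3.** *For good data and every $x$, there are distinct zeros $\zeta_l$ of $\Phi_x$, $l\in L$, with $\zeta_l-z_l$ negligible. Only $O(\ell)$ zeros remain. Moreover $e_{A^*}(k)=-\bar m(d_k+n)+\Xi_k$, where*

$$\Xi_k\prec t^{1/2},\qquad \Xi_k-\Xi_l\prec\big(1+t|\theta_k-\theta_l|+|x_k-x_l|\big)^{1/2}.\tag{9}$$

*Proof.* For $l\in L$, (4) and (G1) show that the left side of the second identity in (5) is at least $\frac12e^{2c\ell}$ at $z_l$. Since $1-|\zeta|^2\le2|z-\zeta|$, some zero is negligibly close to $z_l$. These zeros are distinct by (G2), and $|L|=x+O(\ell)$.

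Now take $x=x_k$ in (4) and use (G2). This gives

$$\log w_k=-\sum_{y<x_k}m_y-\sum_{l:\,x_l<x_k}\log|z_k-z_l|^2+O(\ell\log t).\tag{10}$$

Hence $e_{A^*}(k)$ contains the sum $\sum_{l\neq k}(1_{d_l<0}-1_{x_l<x_k})\log|z_k-z_l|^2$. Its mean in (G4) is, up to $O(1)$,

$$\int\big(n-v(\theta)t-x_k\big)\log|z_k-e^{i\theta}|^2\,d\lambda=v(\theta_k)t .$$

Since $2\cos\theta=-(1+\bar m)v(\theta)$, the mean terms add up to $-\bar m(d_k+n)$. The bounds (9) follow from (G3), (G4) and

$$\int\big(\log|z_k-e^{i\theta}|-\log|z_l-e^{i\theta}|\big)^2d\lambda\le C|\theta_k-\theta_l|.\qquad\square$$

**Remark 1.** Formula (10) and Lemma 4 below are AL analogs of the scattering relation and the effective velocities of [2]. The maximization of $W$ is a discrete form of the Lax–Levermore problem [15].

## 4 Dynamics: the Solitons at the Cut

In this section we bound the expected number of solitons at the cut, with the sharp constant. Each such soliton is moved away by a small kink, into a layer thick enough for a law of large numbers to apply. The three scales involved are

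$$\Delta=t^{0.501},\qquad b=t^{0.45},\qquad \varepsilon=t^{-0.549}.$$

### 4.1 Freezing and counting

Call a set $A$ *admissible* if it agrees with $A^*$ outside $\{k:|d_k|\le\Delta\}$.

**Lemma 4.** *For good data and $|y-n|\le\ell$, the non-admissible sets have probability at most $e^{-\sqrt t}$, both under $Q_y$ and under each $Q_y(\,\cdot\mid j\notin A)$.*

*Proof.* In the second case, omit $j$ throughout. Let $A^\flat$ consist of the $y$ solitons with the smallest $d_k$. By (G4), it differs from $A^*$ only in solitons with $d_k\prec t^{1/2}$, and their number is $\prec t^{1/2}$. For $|A|=y$ put $s=1_A-1_{A^\flat}$, and let $S$ be the support of $s$. Then $\sum s_k=0$ and

$$\log\frac{W(A)}{W(A^\flat)}=\sum_ks_ke_{A^\flat}(k)+\sum_{k\ne l}s_ks_l\log|z_k-z_l| .$$

The kernel $\log|1-(1-t^{-30})z\bar z'|$ is negative definite. By (G2), the last sum is therefore at most $C|S|\log t$. Lemma 3 now bounds the right side by

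$$-\sum_{k\in S}(\bar m|d_k|-D_0),\qquad D_0=t^{1/2}(\log t)^C .$$

By (G4), $\sum_S|d_k|\ge c|S|^2$ when $|S|\ge D_0$. There are at most $N^{|S|}$ sets for each value of $|S|$. So the event $|S|\ge C_1D_0$ has probability at most $e^{-t}$, if $C_1$ is large.

If $|S|<C_1D_0$, then $e_A(k)+\bar m(d_k+n)\prec t^{1/2}$ for all $k$. Suppose that such an $A$ contains some $k$ with $d_k>\Delta$. There is $l\notin A$ with $d_l\prec t^{1/2}$, and exchanging $k$ for $l$ multiplies $W$ by at least $e^{\bar m\Delta/2}$. This exchange is at most $N^2$ to one. The case $k\notin A$, $d_k<-\Delta$ is symmetric. □

In particular, $|u_j|\le b$ implies $|d_j|\le\Delta$.

**Lemma 5.** *For good data and continuous $h\ge0$,*

$$\sum_{j:\,-b\le u_j\le0}h(\theta_j)\le b\Big(\beta\int h\,d\lambda+o(1)\Big).$$

*Proof.* Let $u_j,u_l\in[-b,0]$ and $|\theta_j-\theta_l|\le r=t^{-1/5}$. Negative correlation gives $p_j/2\le Q_n(j\in A,\,l\notin A)\le p_j$, and likewise with $j$ and $l$ exchanged. Since $b\ll\sqrt t$, we may restrict these events to admissible sets.

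Exchanging $l$ for $j$ in an admissible set $B\cup l$ multiplies $W$ by $\exp(e_B(j)-e_B(l))$. By (G2) and (G4), replacing $B$ by $A^*$ changes the exponent by at most

$$C\log t+2\sum_{|d_k|\le\Delta,\ k\ne j,l}\Big|\log\frac{|z_j-z_k|}{|z_l-z_k|}\Big|\prec r\Delta .$$

Together with (9), this gives $u_j-u_l+\bar m(d_j-d_l)\prec t^{2/5}$.

So, within each arc of length $r$, the $d_j$ being counted lie in an interval of length $\beta b(1+o(1))$. By (G4), the number of these solitons is at most $\beta b\,r(1+o(1))/2\pi$. Sum over the arcs. □

### 4.2 Moving one soliton

For good data, call a pair $(j,x)$ *regular* if the following hold.

(R1) $M:=|\psi_j(x)|^2\ge\ell^{-2}$. In particular $j\in\mathcal N$.

(R2) The angles $\theta_k$, $k\in\mathcal N$, are mutually $t^{-1/4}$-separated, and $|\theta_k+\theta_j|\ge t^{-1/4}$ (mod $2\pi$) for $k\in\mathcal N\setminus j$.

(R3) No $l\ne j$ has both $|x_l-x|\le t^{0.502}$ and $|\theta_l-\theta_j|\le t^{-0.53}$.

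(R4) There are distinct zeros $\zeta_l$ of $\Phi_x$, $l\in L$, with $|\zeta_l-z_l|\le t^{-100}$, such that all other zeros are at distance at least $t^{-1/4}$ from $z_j$.

Let $r_j=\sum|\psi_j(x)|^2$, summed over the $x$ for which $(j,x)$ is regular. Put $r_j=0$ if the data are not good. Note that $r_j$ does not depend on $n$. The next lemma is proved in the Appendix.

**Lemma 6.** $\mathbb E\sum_j(1-r_j)=o(N)$.

We now come to the central estimate. Tildes refer to the data after the kink, and $[\![X]\!]=\tilde X-X$.

**Lemma 7.** *Fix $\kappa,K>0$. Let $(j,x)$ be regular, with $|\sin\theta_j|\ge\kappa$ and $|u_j|\le K$. Apply the kink at $x$ by an angle $|\chi|\le2\varepsilon$, and suppose that the new data are good. Then the new solitons can be labelled so that, uniformly as $t\to\infty$,*

$$[\![\theta_j]\!]=o(1),\qquad \|[\![\psi_j]\!]\|=o(1),\qquad \tilde M/M\to1,$$

$$[\![u_j]\!]=(1+o(1))\,\bar m\,v'(\theta_j)\,tM\chi+o(1),\qquad [\![\alpha^{[j]}_y]\!]=o(1)\quad(|y-n|<\ell).$$

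*Proof. Step 1: the eigenvalues.* We use the form (7) of the new matrix. For far $k$, $\psi_k$ is an eigenvector of $\mathcal C_\chi$ up to a negligible error. By (G2) for the new data, it determines a new soliton with $[\![z_k]\!]$ and $[\![\psi_k]\!]$ negligible.

For $k\in\mathcal N$, $\psi_k$ is almost orthogonal to all these new eigenvectors, and $\|(\mathcal C_\chi-z_k)\psi_k\|\le|\chi|$. So one of the remaining eigenvalues lies within $O(\varepsilon)$ of $z_k$. By (R2) this defines a bijection, and $\|[\![\psi_k]\!]\|=O(\varepsilon t^{1/4})$. Hence $\tilde M/M\to1$. The identity $[\![z_j]\!]\langle\tilde\psi_j,\psi_j\rangle=\langle\tilde\psi_j,(\mathcal C_\chi-\mathcal C)\psi_j\rangle$ gives, up to a negligible term,

$$[\![\theta_j]\!]=-(1+o(1))M\chi .\tag{11}$$

*Step 2: the far weights.* For $l\in L$ the polynomial $\varphi_{x_l}$ is unchanged. By (4) and (G2), $[\![\log w_l]\!]$ is negligible. For $l\in R$, the same argument in the reversed chain shows that $[\![\log|\psi_l(N-1)|^2]\!]$ is negligible. By the second identity in (4), every far $l$ therefore satisfies, up to a negligible term,

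$$[\![\log w_l]\!]=-1_R(l)\sum_{k\in\mathcal N}[\![\log|z_l-z_k|^2]\!].\tag{12}$$

*Step 3: reduction to a strip.* Let $\mathcal S=\{k:|d_k|\le2\Delta\}$ and $A_0=A^*\setminus\mathcal S$. We have $|d_j|\le\Delta$, and $[\![d_k]\!]=o(\Delta)$ for all $k$. By Lemma 4, for both sets of data we may assume that $A\setminus\mathcal S=A_0$, at a cost $e^{-\sqrt t}$ in probability. What remains is the ensemble on $\mathcal S$ with the weights

$$\hat w_l=w_le^{2t\cos\theta_l}\prod_{k\in A_0}|z_l-z_k|^2 .$$

By (R2) and $|\sin\theta_j|\ge\kappa$, every $k\in\mathcal N\setminus j$ has $|d_k|\ge ct^{3/4}$. So all $l\in\mathcal S\setminus j$ are far, and (12) gives, up to a negligible term,

$$g_l:=[\![\log\hat w_l]\!]=\sum_{k\in\mathcal N}\big(1_{A_0}(k)-1_R(l)\big)[\![\log|z_l-z_k|^2]\!].$$

Consider a term with $k\ne j$ and a non-zero coefficient. Either $d_k<0$ and $l\in L$, or $d_k>0$ and $l\in R$. In both cases $|v(\theta_l)-v(\theta_k)|t\ge|d_k|-2\Delta$, so $|\theta_l-\theta_k|\ge ct^{-1/4}$. For $k=j$, condition (R3) gives $|\theta_l-\theta_j|\ge t^{-0.53}$, since otherwise $|x_l-x|\le4\Delta$. Thus

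$$\max_{l\in\mathcal S\setminus j}|g_l|\prec\varepsilon t^{0.53}=t^{-0.019}.$$

The nodes in $\mathcal S\setminus j$ move negligibly, and $\prod_{A_0}\bar z_k$ changes by $O(\ell\varepsilon)$. Formula (6) and Lemma 1 now give the claim about $\alpha^{[j]}$.

*Step 4: the motion of $j$.* We compute in the ensemble on $\mathcal S$. By Lemma 1, the $g_l$ change $u_j$ by $o(1)$.

By (G4), $\mathcal S$ has $\prec1+s\Delta$ members within angle $s$ of $\theta_j$. Hence

$$\sum_{l\in\mathcal S\setminus j}\big|[\![\log|z_j-z_l|^2]\!]\big|\prec t^{0.53}\,|[\![\theta_j]\!]|+o(1),\tag{13}$$

and this bounds the effect on $u_j$ of moving the node $z_j$.

It remains to find $[\![\log\hat w_j]\!]$. We have $w_j=M/|\varphi_x(z_j)|^2$, and the polynomial $\varphi_x$ is unchanged. Factor it as in (R4). The remaining zeros, and the members of $\mathcal N\cap A_0$, contribute $O(\ell\varepsilon t^{1/4})$. Therefore

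$$[\![\log\hat w_j]\!]=2t[\![\cos\theta_j]\!]+\sum_{k\text{ far}}(1_{A_0}-1_L)(k)\,[\![\log|z_j-z_k|^2]\!]+o(1).$$

The terms with $k\in\mathcal S$ are bounded by (13). If $k\notin\mathcal S$ has a non-zero coefficient, then $x_k$ lies between $x$ and $n-v(\theta_k)t$, up to $\ell$. Writing $s=|\theta_k-\theta_j|$, this forces $s\ge c\Delta/t\gg\varepsilon$ and $|x_k-x|\le Cst$. By (G4), a dyadic range of $s$ contains $\prec s^2t$ such $k$. So those with $s\le t^{-0.1}$ contribute $\prec t^{0.9}|[\![\theta_j]\!]|$, up to a negligible term.

For the other terms we linearize and apply (G4). They contribute $[\![\theta_j]\!]$ times

$$\int\big(n-v(\theta)t-x\big)\cot\frac{\theta_j-\theta}2\,d\lambda+o(t)=v'(\theta_j)t+o(t),$$

where the integral is a principal value. Since $2\cos\theta=-(1+\bar m)v(\theta)$, we conclude that

$$[\![u_j]\!]=-\big(\bar m\,v'(\theta_j)+o(1)\big)\,t\,[\![\theta_j]\!]+o(1).$$

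This is $O(t^{0.451})$, so the error $e^{-\sqrt t}$ made in Step 3 is harmless. Now use (11). □

### 4.3 The density of solitons at the cut

Let $F$ be as in Theorem 1, with $0\le F\le1$. Let $G\ge0$ be local and continuous. A subscript $n$ denotes translation to the cut, and $F_n$ is evaluated at time $0$.

**Proposition 1.** *Let $f\in C_c(\mathbb R)$ and $h\in C(\mathbb T)$ be non-negative, with $h$ vanishing near the zeros of $\sin2\theta$. Then*

$$\mathbb E\Big[F_n\sum_jr_j\,h(\theta_j)f(u_j)\,G_n(\alpha^{[j]})\Big]\le\beta\int h\,d\lambda\int f\,du\ \ \mathbb E\big[F_n\,G_n(\alpha(t))\big]+o(1).$$

*Proof.* Expand $r_j$ as a sum over $x$, and average the term with index $x$ over the kinks at $x$. Fix $x$ and one orbit of these kinks, parametrized by $\chi$. At a total cost $o(1)$, we discard the orbits on which the angles giving data that are not good have measure greater than $t^{-5}$.

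Call $(\chi,j)$ a *source* if $(j,x)$ is regular at the angle $\chi$ and $h(\theta_j)f(u_j)\ne0$. A source has $|d_j|\le\Delta$ and $|\cos\theta_j|\ge c$, so $|x-n|\ge ct$. Hence $F_n$, being local and gauge invariant, is constant on any orbit that has a source.

Link a source $(\chi,j)$ to the pairs $(\tilde\chi,j)$, labelled as in Lemma 7, for which the data are good, $|\tilde\chi-\chi|\le\varepsilon$ and $-b\le\tilde u_j\le-\sqrt b$. Put $a=\bar m|v'(\theta_j)|tM$, so that $a\varepsilon\gg b$. Lemma 7 has three consequences.

- Each source is linked to a set of angles of measure at least $(1-o(1))\,b/a$.
- Two sources linked to the same pair have almost equal eigenvectors, so they are themselves related as in Lemma 7. Hence the integral of $af(u_j)\,d\chi$, over the sources linked to a given pair, is at most $\int f+o(1)$.
- Along a link, $M$ changes by a factor $1+o(1)$, while $h(\theta_j)$ and $G_n(\alpha^{[j]})$ change by $o(1)$.

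Integrate over the links in both orders. Then sum over $x$, using $\sum_x|\psi_j(x)|^2=1$. The left side of the proposition is at most

$$\frac{\int f+o(1)}{b}\ \mathbb E\Big[1_{\rm good}\,F_n\sum_{-b\le u_j\le-\sqrt b}\big(h(\theta_j)+o(1)\big)\big(G_n(\alpha^{[j]})+o(1)\big)\Big]+o(1).$$

By (3) and translation invariance, $\mathbb E\,m_y(t)=\bar m+o(1)$ near the cut. So, with probability $1-o(1)$, $m_y(t)\le b^{1/4}$ at any fixed number of sites around $n$.

By (4) and (5), $|\psi^t_j(y+1)|^2\le4e^{m_y(t)}|\psi_j^t(y)|^2$. On the event just described, $u_j\le-\sqrt b$ therefore implies $p_j(y)=o(1)$ at these sites. Then (6) gives $G_n(\alpha^{[j]})=G_n(\alpha(t))+o(1)$. Lemma 5 completes the proof, and also controls the complementary event. □

## 5 The Limit States

We now let $t\to\infty$. A count of mass turns the inequality of Proposition 1 into an identity, and we then show that this identity determines the state.

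### 5.1 The removal identity

For $\alpha\in\mathbb D^{\mathbb Z}$, let $\mathcal C$ be the CMV matrix on $\ell^2(\mathbb Z)$, and let $\Pi$ be the projection onto the sites $y<0$. The matrix determines $\alpha$, and we identify the two.

Solutions of $\mathcal C\xi=z\xi$ correspond to solutions of the Szegő recursion [19]. For $|z|=1$, a non-zero solution that is square-summable at $-\infty$ is unique up to a constant and vanishes nowhere. In particular, eigenvalues are simple.

Let $\psi$ be a unit eigenvector with eigenvalue $z$. Put $\tau_y=\sum_{y'\ge y}|\psi(y')|^2$ and $u=\log\frac{1-\tau_0}{\tau_0}$. The Gram–Schmidt process, applied to the projections of the $\delta_y$ onto $\psi^\perp$, gives the orthonormal basis

$$\mathbf e_y=\sqrt{\tau_y/\tau_{y+1}}\,\Big(\delta_y-\frac{\bar\psi(y)}{\tau_y}\,1_{[y,\infty)}\psi\Big)$$

of $\psi^\perp$. Let $\mathcal C^{[\psi]}$ be the matrix of $\mathcal C$ in this basis. Its entries depend continuously on $(\alpha,\psi)$. In a finite chain it is the Lax matrix of $\alpha^{[j]}$.

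The coordinates of $1_{(-\infty,y')}\psi$ in this basis are $\tau_{y'}\xi(y)$ for $y<y'$, where $\xi(y)=\psi(y)/\sqrt{\tau_y\tau_{y+1}}$. It follows that

$$\mathcal C^{[\psi]}\xi=z\xi,\qquad\sum_{y'<y}|\xi(y')|^2=\frac{1-\tau_y}{\tau_y}.\tag{14}$$

We say that a finite measure $\mu$ on $\mathbb D^{\mathbb Z}$ has *property* $(P_\beta)$ if it is gauge invariant, $\mathcal C$ has pure point spectrum $\mu$-almost everywhere, and

$$\int\sum_jH\big(\mathcal C^{[\psi_j]},z_j,u_j\big)\,d\mu=\beta\iiint H(\mathcal C,z,u)\,d\mu\,d\lambda\,du\tag{15}$$

for all measurable $H\ge0$.

Let $\mu_t^F$ be the law of $\alpha(t)$, weighted by $F(\alpha(0))$. Choose times tending to infinity along which $\mu_t^F\to\mu^F$ and $\mu_t^{1-F}\to\mu^{1-F}$ weakly. Their sum $\mu$ is a translation invariant probability measure. By (3) and lower semicontinuity, $\int m_0\,d\mu\le\bar m$. So $\mu$ is carried by $\mathbb D^{\mathbb Z}$.

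**Proposition 2.** *The measure $\mu^F$ has property $(P_\beta)$.*

*Proof.* Gauge invariance is inherited from the data and from $F$.

*Step 1: tightness.* Choose the cut uniformly among the allowed sites and translate it to $0$. Give the triple $(\alpha(t),z_j,\psi_j^t)$ the weight $r_j\,\omega(\psi_j^t)$, where $\omega(\psi)=|\psi(0)|^2+|\psi(1)|^2$. We claim that the resulting measures are tight, with $\psi$ in $\ell^2$ modulo phase.

Let $I_j$ be the smallest interval such that $\psi^t_j$ has mass at most $e^{-K}$ on each side of it. If $n-1,n\in I_j$, then $|u_j|\le K$. Proposition 1 with $F=G=1$ gives

$$\mathbb E\sum_jr_jh(\theta_j)\,\big|I_j\cap[N/3,2N/3]\big|\le C(K+1)N .$$

So the solitons with $h(\theta_j)=1$ for which this intersection is longer than $D$ carry weight $O(K/D)$. The mass outside the $I_j$ carries weight $O(e^{-K})$. By (8), the solitons with $h(\theta_j)\ne1$ carry weight $O(\lambda\{h\ne1\})$. The cuts within $D+2$ of the ends of the range carry weight $o(1)$. In all other cases $\psi^t_j$ has mass at most $2e^{-K}$ outside $[-D-2,D+2]$. This proves the claim.

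*Step 2: an inequality.* Any limit of these measures is carried by triples in which $\psi$ is a unit eigenvector with eigenvalue $z$. By Lemma 6, its $(\alpha,z)$ marginal is $\mu(d\alpha)$ times the sum of the spectral measures of $\delta_0$ and $\delta_1$.

These spectral measures are therefore pure point. By translation invariance, so is the spectrum of $\mathcal C$. Since eigenvalues are simple, the limit measure is $\int\sum_j\omega(\psi_j)\delta_{(\alpha,z_j,\psi_j)}\,d\mu$. The same identification holds with the weights $F$ and $1-F$.

Apply Proposition 1 with $G$ a function of finitely many matrix entries. By lower semicontinuity, (15) holds with "$\le$" for $\mu^F$ and for $\mu^{1-F}$. Here we use that, by (8), the eigenvalues at the zeros of $\sin2\theta$ carry no weight. It now suffices to prove equality for the sum $\mu$.

*Step 3: equality.* Let $\Omega$ be the set of $(\alpha,z)$ admitting a non-zero solution $\xi$ that is square-summable at $-\infty$. On $\Omega$ put

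$$K_y=\sum_{y'<y}|\xi(y')|^2,\qquad \delta=\log(K_2/K_0)>0 .$$

By (14), the left side of (15) is carried by $\Omega$, and

$$\omega(\psi)=\frac1{1+e^{u}}-\frac1{1+e^{u+\delta}},$$

with $\delta$ evaluated at $(\mathcal C^{[\psi]},z)$. This positive function has $u$-integral $\delta$. Since $\sum_j\omega(\psi_j)=2$, Step 2 gives

$$2\le\beta\iint_\Omega\delta\,d\mu\,d\lambda .$$

Let $\gamma(z)$ be the Lyapunov exponent of the Szegő recursion in an ergodic component of $\mu$. We use two facts about ergodic coefficients with $\mathbb E\,m_0<\infty$.

- The Thouless formula gives $2\int\gamma\,d\lambda=\mathbb E\,m_0$ [19, §10.5].
- By Kotani theory, $\{\gamma=0\}$ is an essential support of the absolutely continuous spectrum [19, §10.11]. Here this means that $\gamma>0$ almost everywhere.

Since $\limsup y^{-1}\log K_y\le2\gamma$, the ergodic theorem yields

$$2\le\beta\iint_\Omega\delta\ \le\ 4\beta\iint_\Omega\gamma\ \le\ 2\beta\int m_0\,d\mu\ \le\ 2 .$$

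All these inequalities are thus equalities. The first shows that (15) is an equality on $\Omega$. The third shows that $\Omega$ has full measure. □

### 5.2 The removal identity determines the state

The *reflection* $\alpha_y\mapsto-\bar\alpha_{-2-y}$ amounts to reading $\mathcal C$ backwards. It exchanges $\Pi$ and $1-\Pi$.

**Proposition 3.** *There is at most one probability measure $\mu$ such that both $\mu$ and its reflection have property $(P_\beta)$.*

*Proof. Step 1: coordinates.* Put $p_j=\|\Pi\psi_j\|^2$. By (15), $\sum p_j(1-p_j)$ has mean $\beta$, so it is finite almost surely. In the eigenbasis, $\Pi$ thus differs from a coordinate projection by a Hilbert–Schmidt operator.

Call a set $A$ of eigenvalues a *chart* if the range of $\Pi$ is the graph of a Hilbert–Schmidt operator $X:\ell^2(A)\to\ell^2(A^c)$. Charts exist [17, §7.1], and any two differ by finitely many exchanges. Put $Z_A=\det(1+X^*X)$. The numbers $1/Z_A$ are the non-zero squared moduli of the normalized Plücker coordinates of the range of $\Pi$. By the Cauchy–Binet formula,

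$$\sum_AZ_A^{-1}=1 .$$

The operator $(1-\Pi)\mathcal C\Pi$ has rank one, and hence so does $\mathcal CX-X\mathcal C$. Therefore

$$X_{jk}=\frac{a_j\bar b_k}{z_j-z_k},\qquad j\notin A,\ k\in A,$$

with $a,b\in\ell^2$. No $a_j$ or $b_k$ vanishes, because $0<p_j<1$ for every eigenvalue. (Kernels of this form occur in [6].) Put

$$\mathfrak a=\sum_{j\notin A}|a_j|^2\delta_{z_j},\qquad\mathfrak b=\sum_{k\in A}|b_k|^2\delta_{z_k}.$$

This pair is defined up to the scaling $(c\mathfrak a,\mathfrak b/c)$. We fix the scaling by $\mathfrak b(\mathbb T)=1$, and write $Z_A=Z(\mathfrak a,\mathfrak b)$.

The pair $(\mathfrak a,\mathfrak b)$ determines $(\mathcal C,\Pi)$ up to unitary equivalence. The subspaces spanned by $\{\delta_{y'}:y'<y\}$ are obtained from the range of $\Pi$ by successive sums and intersections with images under $\mathcal C^{\pm1}$. So the matrix $\mathcal C$ is determined up to diagonal unitary conjugation. Its entries $\rho_y\rho_{y+1}$ are positive, so the diagonal is $2$-periodic, and $\alpha$ is determined up to a common phase.

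Sample $\alpha$ from $\mu$, and then a chart with probability $1/Z_A$. Since $\mu$ is gauge invariant, it suffices to determine the resulting law $\mathbf P$ of $(\mathfrak a,\mathfrak b)$.

*Step 2: the identity in these coordinates.* Removing $\psi_j$ replaces the range of $\Pi$ by its projection onto $\psi_j^\perp$. The charts of $\mathcal C^{[\psi_j]}$ are therefore the charts of $\mathcal C$ that omit $j$. In such a chart, removal deletes row $j$ of $X$, that is, the atom of $\mathfrak a$ at $z_j$.

Moreover, $e^{u_j}$ is the squared norm of this row as a functional on the projected graph. So it equals $|a_j|^2$ times a function of $\mathcal C^{[\psi_j]}$, $A$ and $z_j$. Thus $du=ds/s$, where $s=|a_j|^2$. Summing (15) over the charts, we get

$$\mathbf E\sum_jH\big(\mathfrak a-s_j\delta_{z_j},\mathfrak b,z_j,s_j\big)=\beta\,\mathbf E\iint H(\mathfrak a,\mathfrak b,z,s)\frac{Z(\mathfrak a,\mathfrak b)}{Z(\mathfrak a+s\delta_z,\mathfrak b)}\,d\lambda\,\frac{ds}s.\tag{16}$$

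This is a Georgii–Nguyen–Zessin equation [16].

The range of $1-\Pi$ is the graph of $-X^*$. So the reflected measure gives the same equation with $\mathfrak a$ and $\mathfrak b$ exchanged, in the scaling $\mathfrak a(\mathbb T)=1$. The ratio in (16) is at most one. It follows that $\sum_k|b_k|^{2/3}<\infty$ almost surely. Hence the function

$$V(z)=\sum_k\frac{|b_k|^2}{|z-z_k|^2}$$

satisfies $\int V^{1/3}d\lambda<\infty$.

*Step 3: the law of $\mathfrak a$ given $\mathfrak b$.* Let $\Gamma$ be the law of the gamma process, whose atoms $(z,s)$ form a Poisson process of intensity $\beta e^{-s}d\lambda\,ds/s$. The operator $X^*X$ is a sum of positive rank one operators, one for each atom of $\mathfrak a$, with traces $s_jV(z_j)$. Since $V^{1/3}$ is integrable, $Z(\cdot,\mathfrak b)$ is finite $\Gamma$-almost surely.

Split $\mathfrak a=\mathfrak a_>+\mathfrak a_\le$ into the atoms of mass greater than $\eta$ and the rest. Iterating (16) shows that, given $\mathfrak b$ and $\mathfrak a_\le$, the law of $\mathfrak a_>$ is proportional to

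$$e^{\mathfrak a_>(\mathbb T)}\,Z(\mathfrak a_>+\mathfrak a_\le,\mathfrak b)^{-1}\,\Gamma(d\mathfrak a_>).\tag{17}$$

Suppressing $\mathfrak b$, we have

$$Z(\mathfrak a_>)\le Z(\mathfrak a_>+\mathfrak a_\le)\le Z(\mathfrak a_>)\,Z(\mathfrak a_\le),$$

and $Z(\mathfrak a_\le)\to1$ almost surely as $\eta\to0$. So (17) is asymptotic, in total variation, to the law obtained by setting $\mathfrak a_\le=0$. That law depends on $\mathfrak b$ alone.

The same bounds show that $e^{\mathfrak a(\mathbb T)}Z^{-1}\Gamma(d\mathfrak a)$ has finite, positive mass. Once normalized, it also has the conditional laws (17), and so it has the same asymptotics. It is therefore the law of $\mathfrak a$ given $\mathfrak b$.

*Step 4: the joint law.* Write $\mathfrak a=s\hat{\mathfrak a}$ with $\hat{\mathfrak a}(\mathbb T)=1$. Under $\Gamma$, the total mass $s$ is independent of $\hat{\mathfrak a}$ and has density proportional to $s^{\beta-1}e^{-s}$ (see [22]). Let $\mathcal D$ be the law of $\hat{\mathfrak a}$. Step 3 says that

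$$Z\,\mathbf P=\mathcal D(d\hat{\mathfrak a})\,\mathfrak m(d\mathfrak b)\,s^{\beta-1}ds$$

for some $\sigma$-finite measure $\mathfrak m$. By reflection, we also have $Z\,\mathbf P=\mathfrak m'(d\hat{\mathfrak a})\,\mathcal D(d\mathfrak b)\,s^{\beta-1}ds$ for some $\mathfrak m'$. So $\mathfrak m$ is a multiple of $\mathcal D$. The multiple is fixed because $\mathbf P$ has mass one. □

### 5.3 Thermalization and mixing

*Proof of Theorem 1.* We may assume that $0\le F\le1$ and $\mathbb EF>0$. By Proposition 2, every limit point $\mu^F$ has property $(P_\beta)$.

So does its reflection. Indeed, the reflection followed by $\alpha_y\mapsto(-1)^y\alpha_y$ preserves both (2) and the law of the data. The second map changes $\mathcal C$ to $-\mathcal C$ up to diagonal conjugation, and so it preserves $(P_\beta)$.

The same argument applies to the random phase data $\nu_\beta$, which are stationary in time. Hence $\nu_\beta$ and its reflection have property $(P_\beta)$. By Proposition 3, $\mu^F=(\mathbb EF)\,\nu_\beta$. As every limit point is the same, $\mu_t^F$ converges. □

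*Proof of Theorem 2.* By Theorem 1 and density, the time-one map is mixing on the gauge invariant functions. The full system is a circle extension of this factor. A weakly mixing isometric extension of a mixing map is mixing, by a theorem of Rudolph [18]. So it suffices to exclude non-constant eigenfunctions.

Decompose an eigenspace into characters of the gauge group. If $H_1$ and $H_2$ lie in the same component, then $H_1\bar H_2$ is invariant under both the gauge group and the time-one map, and hence is constant. Each component is thus at most one-dimensional.

The lattice shift commutes with (2) and with the gauge group, so each component consists of eigenfunctions of the shift. These are constant, since $\nu_\beta$ is a product measure. The time-one map is therefore mixing, and so is the flow. □

## Appendix: Proofs of Lemma 2 and Lemma 6

Localization for these matrices, and its use in decoupling distant blocks, are known [19, 21]. We include the short arguments needed here.

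*Proof of Lemma 2.* For $y<x$, the relations (4), (8) and (5) give

$$\mathbb E\sum_k|\psi_k(x)\psi_k(y)|=\mathbb E\int\Big|\frac{\varphi_y}{\varphi_x}\Big|d\lambda=c_1^{\,x-y},\qquad c_1=\mathbb E\frac{\rho_0}{|1-\alpha_0|}.$$

The variable $\rho_0/|1-\alpha_0|$ is non-constant and has second moment one, so $c_1<1$. Markov's inequality and $|\psi_k(x_k)|^2\ge1/N$ give (G1).

For (G2) we follow Combes, Germinet and Klein [7]. Let $N_I$ count the eigenvalues in an arc $I$. By (7), a kink changes $N_I$ by at most one. In $N_I(N_I-1)=\sum_x\sigma_x(I)(N_I-1)$, bound the last factor by the count after an independent uniform kink at $x$, and apply (8). This gives $\mathbb E\,N_I(N_I-1)\le(N\lambda(I))^2$. Hence

$$\mathbb P(\text{two eigenvalues lie within }\eta\text{ of each other})\le CN^2\eta .\tag{18}$$

Next, $\Phi_x$ is unchanged by the kinks at $x$. By (8), the probability that some $z_k$ lies within $\eta$ of a zero of $\Phi_{x_k}$ is $O(N^3\eta)$. This proves (G2). Property (G3) is Bernstein's inequality.

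For (G4), first let $T(\theta,x)$ be real and Lipschitz in $\theta$, with a polynomially bounded constant. Let $\mathcal C^{(x)}$ be the block on $[x-3\ell,x+3\ell]$, obtained by replacing the two boundary coefficients by their phases. It is a chain of the same kind.

By the localization bound above, with overwhelming probability those of its eigenvectors that contribute at $x$ are eigenvectors of $\mathcal C$ up to negligible errors. So $\sum_{k,x}|\psi_k(x)|^2T(\theta_k,x)$ is negligibly close to $\sum_xY_x$, where

$$Y_x=\langle\delta_x,T(\mathcal C^{(x)},x)\delta_x\rangle .$$

The $Y_x$ are $O(\ell)$-dependent. By (8), $\mathbb EY_x=\int T\,d\lambda$ and $\mathbb EY_x^2\le\int T^2d\lambda$. Bernstein's inequality, applied in each residue class, gives the bound in (G4) for this sum, with negligible probability of failure.

Now smooth $1_D\phi$ at scale $1/t$ across its jumps in $\theta$, and replace $x_k$ by the distribution $|\psi_k|^2$. This affects only the solitons within $\ell$ in $x$, or $1/t$ in $\theta$, of a jump. These layers have area $\prec1$, so by the smooth case they contain $\prec1$ solitons. A union bound over a polynomially fine net of parameters completes the proof. □

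*Proof of Lemma 6.* Fix $x$, and give soliton $j$ the weight $|\psi_j(x)|^2$. We show that each of (R1)–(R4) fails with expected weight $o(1)$.

For (R1), the weight is $O(\ell^{-1})$, because $|\mathcal N|=O(\ell)$.

For (R2), the eigenvectors in $\mathcal N$ are eigenvectors of $\mathcal C^{(x)}$ up to negligible errors. So (18), applied to this block, bounds the failure of separation by $O(\ell^2t^{-1/4})$. The map $\alpha_y\mapsto e^{-i(y+1)\chi}\alpha_y$ preserves the law and all the $|\psi_k|$, and it rotates the spectrum by $\chi$. This gives the same bound for the condition on $\theta_k+\theta_j$.

For (R3) and (R4), fix an orbit of the kinks at $x$ and one good point on it. As in Step 1 of Lemma 7, the far solitons at any good point of the orbit are solitons at the fixed point, and conversely, up to negligible errors and with centers moved by at most $2\ell$. This has two consequences.

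- The far solitons relevant to (R3) have their angles negligibly close to a fixed set of $O(t^{0.502})$ points. The members of $\mathcal N$ are covered by (R2).
- By Lemma 3, the $\zeta_l$ in (R4) can be chosen so that the remaining zeros lie in a fixed set of $O(\ell)$ points.

By (8), the weighted law of $\theta_j$ on the orbit is $\lambda$. The two failures therefore have weights $O(t^{-0.028})$ and $O(\ell t^{-1/4})$. □

## 6 Conclusion

We have shown that the defocusing AL system forgets everything about random phase data except their mass density, and that its Gibbs states are mixing. The proof turns the sensitivity of a soliton's position to its eigenvalue into the identity (15), and then solves that identity.

Several questions remain open. Our argument gives no rate of convergence. For data without random phases, the density of states is not uniform in general. One then expects a generalized Gibbs state, with the constant $\beta$ in (15) replaced by a function of $z$. Proving this would require a substitute for the kink symmetry. The focusing reduction, where the spectrum leaves the unit circle, is not covered. Finally, the ingredients of Section 3 have counterparts for Jacobi matrices, which suggests the same approach to the Toda lattice.

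## References

[1] M. J. Ablowitz, J. F. Ladik, Nonlinear differential-difference equations, J. Math. Phys. 16 (1975).

[2] A. Aggarwal, Asymptotic scattering relation for the Toda lattice; Effective velocities in the Toda lattice, preprints (2025).

[3] A. Aggarwal, M. Nicoletti, Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.

[4] M. Aizenman, S. Goldstein, J. L. Lebowitz, Ergodic properties of an infinite one dimensional hard rod system, Comm. Math. Phys. 39 (1975).

[5] Y. Angelopoulos, R. Killip, M. Visan, Invariant measures for integrable spin chains and integrable discrete NLS, arXiv:1807.08801.

[6] A. Borodin, G. Olshanski, Distributions on partitions, point processes, and the hypergeometric kernel, Comm. Math. Phys. 211 (2000).

[7] J.-M. Combes, F. Germinet, A. Klein, Generalized eigenvalue-counting estimates for the Anderson model, J. Stat. Phys. 135 (2009).

[8] T. V. Dudnikova, A. I. Komech, H. Spohn, On the convergence to statistical equilibrium for harmonic crystals, J. Math. Phys. 44 (2003).

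[9] N. M. Ercolani, G. I. Lozano, A bi-Hamiltonian structure for the integrable, discrete non-linear Schrödinger system, arXiv:math/0504348.

[10] L. Golinskii, Schur flows and orthogonal polynomials on the unit circle, Sb. Math. 197 (2006).

[11] T. Grava, G. Mazzuca, Generalized Gibbs ensemble of the Ablowitz–Ladik lattice, circular β-ensemble and double confluent Heun equation, Comm. Math. Phys. 399 (2023).

[12] O. Kallenberg, On the asymptotic behavior of line processes and systems of non-interacting particles, Z. Wahrsch. Verw. Gebiete 43 (1978).

[13] R. Killip, I. Nenciu, CMV: the unitary analogue of Jacobi matrices, Comm. Pure Appl. Math. 60 (2007).

[14] O. E. Lanford, J. L. Lebowitz, Time evolution and ergodic properties of harmonic systems, Lecture Notes in Physics 38 (1975).

[15] P. D. Lax, C. D. Levermore, The small dispersion limit of the Korteweg–de Vries equation I, Comm. Pure Appl. Math. 36 (1983).

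[16] X. X. Nguyen, H. Zessin, Integral and differential characterizations of the Gibbs process, Math. Nachr. 88 (1979).

[17] A. Pressley, G. Segal, *Loop Groups*, Oxford University Press, 1986.

[18] D. J. Rudolph, k-fold mixing lifts to weakly mixing isometric extensions, Ergodic Theory Dynam. Systems 5 (1985).

[19] B. Simon, *Orthogonal Polynomials on the Unit Circle*, Parts 1 and 2, American Mathematical Society, 2005.

[20] H. Spohn, Hydrodynamic equations for the Ablowitz–Ladik discretization of the nonlinear Schrödinger equation, J. Math. Phys. 63 (2022).

[21] M. Stoiciu, The statistical distribution of the zeros of random paraorthogonal polynomials on the unit circle, J. Approx. Theory 139 (2006).

[22] N. Tsilevich, A. Vershik, M. Yor, An infinite-dimensional analogue of the Lebesgue measure and distinguished properties of the gamma process, J. Funct. Anal. 185 (2001).
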